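\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ud}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\one}{\mathbf{1}}

\title{The ball walk for the Liouville quantum gravity metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\ep$-ball walk on a metric measure space jumps at each step to a uniform point of the ball of radius $\ep$ around its position. We show that on a $\gamma$-Liouville quantum gravity (LQG) surface, for every $\gamma\in(0,2)$, this walk converges to Liouville Brownian motion, with its time parameterization and locally uniformly in the starting point. For $\gamma=\sqrt{8/3}$ this answers a question of Gwynne, Miller and Sheffield about Brownian surfaces. We also prove that the Korevaar--Schoen energies of the LQG metric $\Gamma$-converge to a multiple of the Dirichlet energy. The proof builds on the mating-of-trees law of large numbers that Gwynne and Sung used to construct the Minkowski content of the LQG metric.
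\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and let $h$ be a Gaussian free field (GFF) in the plane. The $\gamma$-Liouville quantum gravity (LQG) surface associated with $h$ is the geometry suggested by the formal tensor $e^{\gamma h}(dx^2+dy^2)$. It exists as a metric measure space, with area measure $\mu_h$ \cite{DS}, metric $D_h$ \cite{DDDF,GM} and dimension $d=d_\gamma>2$. For $\gamma=\sqrt{8/3}$ one obtains the Brownian surfaces, which are the scaling limits of uniform random planar maps \cite{MS}.

The natural diffusion on an LQG surface is Liouville Brownian motion (LBM), which is planar Brownian motion run with the clock given by $\mu_h$ \cite{Ber,GRV}. This definition uses the embedding of the surface in the plane. However, Gwynne and Sung \cite{GS} proved that $\mu_h$ is the Minkowski content of $D_h$, and deduced with the help of \cite{AFS} that the metric space determines its embedding. It should therefore be possible to see LBM directly in the metric.

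On a Riemannian manifold, Brownian motion is the limit of the \emph{ball walk}, which jumps from $x$ to a uniform point in the ball of radius $\ep$ around $x$ (see, e.g., \cite{LM}). This walk makes sense on any metric measure space, and its Dirichlet form is a version of the energy of Korevaar and Schoen \cite{KS}. Limits of such forms were proposed as a general construction of diffusions in \cite{Sturm,KuSt}. The general theory does not identify the limit for LQG, where the measure is not doubling and balls of equal radius have wildly different Euclidean sizes.

The closest earlier result is due to Gwynne, Miller and Sheffield \cite{GMS20}. They obtained Brownian motion on Brownian surfaces, modulo time change, from random walk on a Poisson--Voronoi tessellation, and \cite{AFS} extended this to all $\gamma$. Both papers rely on the invariance principle of \cite{GMS22}, which concerns walks between touching cells of a tiling. Convergence to LBM with its time parameterization is known for mated-CRT maps \cite{BG} and was recently announced for FK--Ising maps \cite{OAI}; see also \cite{Holden,CY} for other recent discrete approximations. The convergence of the ball walk, which involves no auxiliary graph, is among the open problems of \cite{GMS20}. To our knowledge it was not known for any $\gamma$, even modulo time change. We prove it for all $\gamma\in(0,2)$, including the time parameterization.

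Our starting point is the method of \cite{GS}. There, a local quantity at scale $\ep$ is shown to be tight and asymptotically additive, and the independence of mating-of-trees cells \cite{DMS} forces its limit to be deterministic. We use this scheme twice. For the invariant measure of the walk, we run it along a space-filling SLE curve, as in \cite{GS}. For the energy, tightness again comes from mating-of-trees cells, but the law of large numbers has to be run over squares, because energy is spread like Lebesgue measure, which is singular to $\mu_h$. In this second step we borrow the subadditive method of \cite{AK81,DM} and the oscillating test functions of \cite{MT}.

\subsection{Main results}

Let $h$ be a whole-plane GFF with mean zero on the unit circle. Let $\Omega$ be the complement in $\C$ of a deterministic finite set. We call $h+\varphi$ an \emph{admissible field} if $\varphi$ is a random continuous function on $\Omega$, coupled with $h$ in any way. Write $D$ and $\mu$ for its LQG metric and measure on $\Omega$, and $\cB_\ep(x)$ for the open $D$-balls.

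The $\gamma$-quantum cone is admissible with $\Omega=\C\setminus\{0\}$. The unit-area quantum sphere, with marked points at $0$ and $\infty$, is absolutely continuous with respect to an admissible field. So our results cover the Brownian plane and the Brownian sphere.

The $\ep$-ball walk is the Markov chain $(X_k)$ with transition operator
\[
P_\ep f(x)=\frac{1}{\mu(\cB_\ep(x))}\int_{\cB_\ep(x)}f\,d\mu .
\]
(If a ball has infinite mass, let the walk stay put; this will never matter.) Given the field, let $\mathbf P^\ep_x$ be the law of $t\mapsto X_{\lfloor \ep^{-d}t\rfloor}$ started from $x$. Let $\mathrm d_{\mathrm P}$ be the Prokhorov distance for the Skorokhod topology.

\begin{thm}\label{thm:walk}
For each $\gamma\in(0,2)$ there is a deterministic $c\in(0,\infty)$ with the following property. Take any admissible field, and let $\mathbf P_x$ be the law of $t\mapsto \mathsf B_{ct}$, where $\mathsf B$ is the associated LBM started from $x$. Then for every compact $K\subset\Omega$,
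\[
\sup_{x\in K}\mathrm d_{\mathrm P}(\mathbf P^\ep_x,\mathbf P_x)\to0\quad\text{in probability as }\ep\to0 .
\]
\end{thm}

Since $D$ determines $\mu$ by \cite{GS}, this is a construction of LBM from the metric alone. We do not obtain almost sure convergence as $\ep\to0$, and we do not compute $c$.

Theorem~\ref{thm:walk} rests on the convergence of the Korevaar--Schoen energies
\[
\cE_\ep(f)=\frac{1}{2\ep^{2d}}\iint_{D(x,y)<\ep}(f(y)-f(x))^2\,\mu(dx)\mu(dy).
\]

\begin{thm}\label{thm:energy}
For each $\gamma\in(0,2)$ there is a deterministic $\sigma\in(0,\infty)$ with the following property. For any admissible field, every sequence of $\ep$ tending to $0$ has a deterministic subsequence $\ep_n$ along which, almost surely, the following holds for every smooth bounded domain $U$ with $\overline U\subset\Omega$.
\begin{enumerate}[(i)]
\item If $f_n\in L^2(\mu)$ vanish outside $U$ and $\sup_n\cE_{\ep_n}(f_n)<\infty$, then $(f_n)$ is relatively compact in $L^2(\mu)$. If in addition $f_n\to f$ in $L^2(\mu)$, then $f\in H^1_0(U)$ and $\liminf_n\cE_{\ep_n}(f_n)\ge\sigma\int|\nabla f|^2$.
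\item Every $f\in H^1_0(U)$ is the limit in $L^2(\mu)$ of functions $f_n$ that vanish outside $U$ and satisfy $\cE_{\ep_n}(f_n)\to\sigma\int|\nabla f|^2$.
\end{enumerate}
\end{thm}

In particular, the LQG spectrum studied in \cite{BW} can be computed from averages over metric balls.

\begin{cor}\label{cor:spectrum}
Fix $U$ as above and $k\ge1$. The $k$th min-max value of $\ep^{-d}(1-P_\ep)$, with zero boundary condition outside $U$, converges in probability to $c$ times the $k$th eigenvalue of LBM killed on leaving $U$.
\end{cor}

\subsection{Notations}

\begin{itemize}
\item We set $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$. Euclidean disks are denoted by $B_r(x)$, the unit disk by $\ud$, and Lebesgue measure by $|\cdot|$. The internal metric of $D$ on an open set $O$ is $D^O$. Functions in $H^1$ are taken to be quasi-continuous.

\item We write $J_\ep(dx,dy)=\ep^{-2d}\one\{D(x,y)<\ep\}\mu(dx)\mu(dy)$, and call a pair with $D(x,y)<\ep$ an \emph{edge}. With $f_{xy}=f(y)-f(x)$, the energy measures are
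\[
\Gamma_\ep(f,g)(dx)=\frac12\int_y f_{xy}\,g_{xy}\,J_\ep(dx,dy),\qquad \pi_\ep(dx)=\frac12\int_y|x-y|^2J_\ep(dx,dy).
\]
We put $\Gamma_\ep(f)=\Gamma_\ep(f,f)$, and $\cE_\ep(f,g)$ is the total mass of $\Gamma_\ep(f,g)$.

\item We set $V_\ep(x)=\ep^{-d}\mu(\cB_\ep(x))$ and $m_\ep=V_\ep\mu$. The walk is reversible for $m_\ep$, and
\begin{equation}\label{eq:form}
\cE_\ep(f,g)=\ep^{-d}\int(f-P_\ep f)\,g\,dm_\ep .
\end{equation}

\item Along a sequence $\ep_n$ we write $\cE_n,\Gamma_n,\pi_n$ and so on, and we often abbreviate $\ep_n$ to $\ep$.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:prelim} collects the results that we cite and describes the strategy. Section~\ref{sec:volume} studies volumes of metric balls using mating of trees. Section~\ref{sec:tight} proves estimates for $\cE_\ep$ that are sharp up to constants. Section~\ref{sec:identify} identifies the limiting energy and proves Theorem~\ref{thm:energy}. Section~\ref{sec:walk} proves Theorem~\ref{thm:walk} and Corollary~\ref{cor:spectrum}.

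\section{Preliminaries}\label{sec:prelim}

\subsection{Whole-plane GFF}

On $\ud\times\ud$ the covariance of $h$ is $-\log|x-y|$. Let $h_r(z)$ be the average of $h$ on $\partial B_r(z)$. The field $h^{z,r}=h(z+r\,\cdot)-h_r(z)$ has the law of $h$. If $B_r(z)\subset\ud$, then $h^{z,r}|_\ud$ is independent of $h_r(z)$, which is $N(0,\log(1/r))$, and $t\mapsto h_{re^{-t}}(z)-h_r(z)$ is a standard Brownian motion. We need the following standard decorrelation property.

\begin{lem}\label{lem:decor}
Let $b\in(0,1/2)$, let $z,z'\in B_{1/2}(0)$ satisfy $|z-z'|\ge b$, and let $r<(b/4)^2$. If $X$ and $X'$ are determined by $h|_{B_r(z)}$ and $h|_{B_r(z')}$ respectively, then
\[
|\mathrm{Cov}(X,X')|\le C_b(\log(1/r))^{-1/2}\|X\|_2\|X'\|_2 .
\]
\end{lem}

\begin{proof}
Maximal correlation between Gaussian spaces is attained by linear functionals \cite[Chapter 10]{Janson}. So we may take $X=(h,\rho)$ and $X'=(h,\rho')$, with $\rho,\rho'$ smooth and supported in the two disks. The function $u(x)=\E[h(x)X']$ has Cameron--Martin norm $\|u\|_\nabla=\|X'\|_2$ and is harmonic in $B_{b/2}(z)$. Also $u(z)=\E[h_{b/4}(z)X']$. Hence $|u|+|\nabla u|\le C_b\|X'\|_2$ on $B_{b/4}(z)$.

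Let $\chi$ equal $1$ on $B_r(z)$, vanish outside $B_{\sqrt r}(z)$, and be harmonic in between. Then $|\mathrm{Cov}(X,X')|=|(u\chi,\rho)|\le\|u\chi\|_\nabla\|X\|_2$, and $\|u\chi\|_\nabla\le C_b(\log(1/r))^{-1/2}\|X'\|_2$.
\end{proof}

\subsection{LQG metric, measure and Brownian motion}\label{sec:facts}

We recall from \cite{GM} that $D_h$ is a length metric with compact closed balls, that it induces the Euclidean topology, and that $D_h^O$ is determined by $h|_O$. Adding a continuous function $\varphi$ to the field multiplies lengths by $e^{\xi\varphi}$ and areas by $e^{\gamma\varphi}$. The law of $(D_h,\mu_h)$ is invariant under rotations about $0$. For fixed $z,r$, put $\fq=r^{\xi Q}e^{\xi h_r(z)}$. Almost surely,
\begin{equation}\label{eq:scaling}
u\mapsto z+ru\quad\text{carries}\quad(\fq D_{h^{z,r}},\,\fq^d\mu_{h^{z,r}})\quad\text{to}\quad(D_h,\mu_h).
\end{equation}
In particular it carries the measure $J_{\ep/\fq}$ of $h^{z,r}$ to the measure $J_\ep$ of $h$. We also use the following facts.

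\begin{enumerate}[(F1)]
\item There is a deterministic $\alpha\in(0,1)$ such that almost surely, on each compact set, $\mu(B_t(x))\le Ct^\alpha$ and $|x-y|\le CD(x,y)^\alpha$ for a random $C$ \cite{AK16,DFGPS}.

\item For each $\zeta>0$, almost surely, on each compact set we have $\ep^{d+\zeta}\le\mu(\cB_\ep(x))\le\ep^{d-\zeta}$ for all small $\ep$ \cite[Theorem 1.1]{AFS}. As $\zeta$ is arbitrary here, constant factors can be absorbed. Below we fix $\zeta=\alpha/20$.

\item Let $O$ be a connected open set, and let $K_1,K_2\subset O$ be disjoint compact connected sets that are not points. Then $D_h^O(K_1,K_2)$ has finite moments of all positive and negative orders, and the $D_h^O$-diameter of $K_1$ has a finite positive moment \cite[Propositions 3.1 and 3.9]{DFGPS}.

\item Let $U$ be as in Theorem~\ref{thm:energy}. LBM killed on leaving $U$ is a Feller process on $U$, with Dirichlet form $\frac12\int|\nabla f|^2$ on $H^1_0(U)\subset L^2(\mu)$. The measure $\mu$ charges no polar set and has full quasi-support. In particular, an $H^1$ function on an open set is determined by its $\mu$-a.e.\ values \cite{GRV,GRV2,AK16}.
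\end{enumerate}

These facts are usually stated for one particular field. Facts (F1), (F2) and (F4) extend to admissible fields, since $\varphi$ is locally bounded. The next lemma will transfer sharp constants between fields, much as in \cite[Section 5]{GS}.

\begin{lem}\label{lem:sandwich}
Consider two admissible fields, the second (marked by primes) being the first plus $\psi$. Suppose that $|\psi-b|\le\delta$ near a compact set $K\subset\Omega$, where $b\in\R$ and $\delta>0$. Then there are positive rationals $t_\pm$ such that for all small $\ep$,
\[
e^{-6\gamma\delta}J_{t_-\ep}\le J'_\ep\le e^{6\gamma\delta}J_{t_+\ep}\ \text{ on }K\times\Omega,\qquad
e^{-3\gamma\delta}V_{t_-\ep}\le V'_\ep\le e^{3\gamma\delta}V_{t_+\ep}\ \text{ on }K .
\]
\end{lem}

\begin{proof}
Choose $t_\pm$ between $e^{\xi(-b\pm\delta)}$ and $e^{\xi(-b\pm2\delta)}$. For $x\in K$ and small $\ep$ we have $\cB_{t_-\ep}(x)\subset\cB'_\ep(x)\subset\cB_{t_+\ep}(x)$. On these balls $d\mu'/d\mu$ lies between $e^{\gamma(b-\delta)}$ and $e^{\gamma(b+\delta)}$. Now use $\xi d=\gamma$.
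\end{proof}

\subsection{Mating-of-trees theory}

Let $h^\gamma$ be the field of a $\gamma$-quantum cone in the circle average embedding. We may couple it with $h$ so that $h^\gamma=h-\gamma\log|\cdot|$ on $\ud$. Its mass $\mu(\ud)$ has a finite positive moment. Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$, parameterized by $\mu$-mass with $\eta(0)=0$. It is continuous, tends to $\infty$ in both directions, and almost surely visits $0$ only once. We use the following results, whose source is \cite{DMS}, in the metric form proved in \cite{GS}.

\begin{enumerate}[(M1)]
\item The law of the pointed curve-decorated metric measure space $(\C,0,D,\mu,\eta)$ is unchanged by re-rooting at $\eta(t)$ and shifting time by $t$. It is also unchanged by replacing $(D,\mu,\eta)$ with $(s^{1/d}D,s\mu,\eta(\cdot/s))$ \cite[Proposition 2.20]{GS}.

\item The interiors of $\eta(-\infty,0]$ and $\eta[0,\infty)$, with their internal metrics, measures and curves, are independent \cite[Proposition 2.23]{GS}.

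\item The $D$-diameter of $\eta[0,1]$ has finite moments of all orders. For each $k\ge1$ and all $r\in(0,1)$,
\[
\PP\{\cB_r(0)\not\subset\ud\}\le C_kr^k,\qquad \E[\mu(\ud\cap\cB_r(0))^k]\le C_kr^{kd-1/2}
\]
\cite[Proposition 3.12, Lemmas 3.4 and 3.11]{GS}.
\end{enumerate}

\subsection{Proof strategy}\label{sec:strategy}

Put $S_0=(-10^{-3},10^{-3})^2$ and $\ud_0=B_{1/500}(0)$, so that $\overline{S_0}\subset\ud_0$. By \eqref{eq:scaling}, a deterministic dilation moves any compact $K\subset\Omega$ into $S_0$ and preserves admissibility. Changing $\varphi$ away from $K$ does not affect small balls centered in $K$. So it is enough to work in the \emph{standard setting}, where $\varphi$ is bounded and continuous on $\C$ and $\overline U\subset S_0$.

The proof has three probabilistic steps.
\begin{enumerate}
\item The measures $m_\ep$ converge to a deterministic multiple of $\mu$ (Proposition~\ref{prop:speed}).
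\item The distortion between $\cE_\ep$ and the Dirichlet energy is controlled by a weight $W_\ep$ that is bounded in every $L^p$ (Corollary~\ref{cor:weights}).
\item The least energy in a square with affine boundary values converges to a deterministic constant (Proposition~\ref{prop:lln}).
\end{enumerate}
Countably many convergences in probability from these three statements suffice for us: we use only rational squares and slopes, and integer $p$ and $M$. Call a deterministic sequence $\ep_n\to0$ \emph{good} if they all hold almost surely along $t\ep_n$, for every rational $t>0$. Every sequence tending to $0$ has a good subsequence. The remaining arguments are carried out for a fixed realization of the field along a good sequence.

\section{Volumes of metric balls}\label{sec:volume}

This section contains our two uses of mating of trees. The first is a law of large numbers.

\begin{prop}\label{prop:speed}
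There are deterministic $a_1,a_2\in(0,\infty)$ such that for every admissible field and $k=1,2$, we have $V_\ep^k\mu\to a_k\mu$ vaguely on $\Omega$, in probability.
\end{prop}

The second is a volume bound that holds at all points at once. Let $\mathbb B=B_{1/2}(0)$. For $s>0$, let $Y(s)\ge1$ be the least number such that, for every $x\in\mathbb B$, the $D_h^{\mathbb B}$-ball of radius $s$ around $x$ has $\mu_h$-mass at most $Y(s)s^d$, and has mass at least $s^d/Y(s)$ if $D_h(x,\partial\mathbb B)\ge s$. This variable is determined by $h|_\ud$.

\begin{prop}\label{prop:volume}
For each $p\ge1$ and all $s>0$, we have $\E[Y(s)^p]\le C_p(1+s^{-d})$.
\end{prop}

Both results start from a one-point estimate.

\begin{lem}\label{lem:moments}
On the quantum cone, $\mu(\cB_1(0))$ has finite moments of all positive and negative orders.
\end{lem}

\begin{proof}
Let $\lambda>1$. By (M1), $\mu(\cB_1(0))$ has the law of $\lambda^d\mu(\cB_{1/\lambda}(0))$. So (M3) gives $\PP\{\mu(\cB_1(0))>\lambda\}\le C_k\lambda^{-k+1/2}$ for every $k$. If $\mu(\cB_1(0))<1/\lambda$, then $\eta[0,1/\lambda]$ has diameter at least $1$. By (M1) and (M3), this has probability $O(\lambda^{-k})$ for every $k$.
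\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
We begin with the quantum cone. By (M1), the process $V(u)=\mu(\cB_1(\eta(u)))$ is stationary, and for $s<t$,
\begin{equation}\label{eq:timeavg}
\int_{\eta[s,t]}V_\ep^k\,d\mu\overset{\text{law}}{=}\ep^d\int_{s\ep^{-d}}^{t\ep^{-d}}V(u)^k\,du .
\end{equation}
Put $a_k=\E[V(0)^k]$. Let $E_N(u)$ be the event that $\eta$ visits the closed unit ball around $\eta(u)$ only during $(u-N,u+N)$. On this event the ball is a compact subset of the interior of $\eta(-\infty,u+N]$, so it is also a ball for the internal metric there. Thus $V(u)^k\one_{E_N(u)}$ is determined by the curve-decorated space traced before time $u+N$. In the same way, it is determined by the space traced after time $u-N$.

By (M1) and (M2), these variables are independent at times more than $2N$ apart. Their time averages therefore converge in $L^2$ to their mean. Since $\E[V(0)^k\one_{E_N(0)^c}]\to0$ as $N\to\infty$, the quantity \eqref{eq:timeavg} converges in probability to $a_k(t-s)$. Vague convergence follows, because $\eta$ is continuous and proper and pushes Lebesgue measure forward to $\mu$.

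Now take any admissible field and a compact $K\subset\Omega$. After a deterministic translation and dilation, $K\subset B_{1/4}(1/2)$, and near $K$ the field is $h^\gamma$ plus a continuous function $\psi$. Pass to a subsequence along which the result for the cone holds almost surely at all rational multiples of $\ep$. Split a test function by a partition of unity, so that $\psi$ varies by at most $\delta$ near the support of each piece. Apply Lemma~\ref{lem:sandwich} to each piece and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
On the quantum cone, call $x$ \emph{$(s,\lambda)$-bad} if $\mu(\cB_s(x))\notin[s^d/\lambda,\lambda s^d]$, where $\lambda>1$. Cut the time axis into intervals of length $s^d/\lambda$. Such an interval $I$ contains no time at which $\eta$ is bad, provided that $\eta(I)$ has diameter less than $s$ and $\mu(\cB_{2s}(\eta(\min I)))\le\lambda s^d$. By (M1), (M3) and Lemma~\ref{lem:moments}, these conditions fail with probability at most $C_p\lambda^{-p}$. Hence
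\begin{equation}\label{eq:bad}
\PP\{\eta[-T,T]\text{ contains a bad point}\}\le C_p(1+T\lambda s^{-d})\lambda^{-p}.
\end{equation}

Choose $r_0>0$ so that, with positive probability, some segment of $\eta$ covers $B_{r_0}(0)$ and stays in $\ud$. This event does not depend on the parameterization, so it is independent of $h^\gamma$. If it occurs and $\mu(\ud)\le T$, then $B_{r_0}(0)\subset\eta[-T,T]$. Take $T=\lambda^{p/2}$ in \eqref{eq:bad}, and recall that $\mu(\ud)$ has a finite positive moment. As $p$ is arbitrary, we get for every $p$ that
\[
\PP\{B_{r_0}(0)\text{ contains an $(s,\lambda)$-bad point}\}\le C_p(1+s^{-d})\lambda^{-p}.
\]

Finally, fix a disk $B_r(z)$ with closure in $B_{r_0}(0)\setminus\{0\}$. The event $\{|h_r(z)|\le1\}$ has positive probability and is independent of $h^{z,r}|_\ud$. On this event, by \eqref{eq:scaling}, lengths and areas for $h^\gamma$ in $B_r(z)$ agree with those for $h^{z,r}$ in $\ud$ up to a deterministic factor $C$. So if the variable $Y(s)$ of $h^{z,r}$ exceeds $C^{d+1}\lambda$, then $B_r(z)$ contains a point that is $(Cs,\lambda)$-bad or $(s/C,\lambda)$-bad. This gives $\PP\{Y(s)>\lambda\}\le C_p(1+s^{-d})\lambda^{-p}$ for every $p$, which proves the claim.
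\end{proof}

\section{Tightness of the energies}\label{sec:tight}

We work in the standard setting. The aim is to compare $\cE_\ep$ with Euclidean quantities without losing any power or logarithm of $\ep$.

Choose a maximal $\ep/4$-separated set $\{z_i\}$ for $D$, and put
\[
A_i=\cB_{\ep/8}(z_i),\qquad H_i=\cB_{\ep/4}(z_i),\qquad \widehat H_i=\cB_{2\ep}(z_i).
\]
The $A_i$ are disjoint and the $H_i$ cover $\C$. Write $i\sim j$ if $H_i\cap H_j\ne\varnothing$, allowing $i=j$. In that case every pair in $A_i\times A_j$ is an edge. Let $B_i$ be the smallest closed disk centered at $z_i$ that contains $\widehat H_i$, and let $r_i$ be its radius. Define $I=\{i:\widehat H_i\subset\ud_0\}$ and
\[
w_i=\max\Big\{1,\ \frac{\mu(\widehat H_i)}{\ep^d},\ \max_{j\sim i}\frac{\ep^d}{\mu(A_j)}\Big\}^2,\qquad W_\ep=\sum_{i\in I}w_i\one_{B_i}.
\]
The weight $W_\ep$ plays the role of the quantities $\mathrm{diam}^2/\mathrm{area}$ in \cite{GMS22}.

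\subsection{Moments of the weight}

For $i\in I$ we have $r_i\le1/250$, so $r_i\in(2^{-k-5},2^{-k-4}]$ for some $k\ge3$. We call $k$ the \emph{level} of $i$.

\begin{prop}\label{prop:weights}
Fix $M\ge0$. For $\ep>0$, $k\ge3$ and $z\in B_{1/4}(0)$, there is a variable $Z_{\ep,k}(z)\ge0$, determined by $h|_{B_{2^{-k}}(z)}$, with the following properties. If $|\varphi|\le M$, then the indices of level $k$ contribute at most $Z_{\ep,k}(z)$ to $W_\ep(z)$. Moreover, for every $p\ge1$,
\[
\sup_{\ep,z}\E\Big[\Big(\sum_kZ_{\ep,k}(z)\Big)^p\Big]<\infty .
\]
\end{prop}

\begin{proof}
Let $R=2^{-k}$. Rescale $B_R(z)$ to $\ud$ by \eqref{eq:scaling}, and put $s=s_k=\ep R^{-\xi Q}e^{-\xi h_R(z)}$. All variables in the next two paragraphs refer to $h^{z,R}|_\ud$, which is independent of $s$. Constants may depend on $M$.

Let $\underline L$ be the least $D^{\mathbb B}$-distance between two points of $\overline{B_{1/8}(0)}$ that are at Euclidean distance at least $1/32$. Let $\overline L$ be the $D^{\mathbb B}$-diameter of $\overline{B_{1/4}(0)}$. Fix finitely many small square annuli in $B_{1/4}(0)$, such that any path that starts in $\overline{B_{1/16}(0)}$ and moves Euclidean distance $1/32$ crosses one of them. Surround the hole of each annulus by four nearly shortest rectangle crossings, and let $L$ be the total length of all these crossings. By (F3), $L$ and $1/\underline L$ have all positive moments, and $\overline L$ has some positive moment.

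Suppose that $i$ has level $k$ and $z\in B_i$. After rescaling, $z_i\in\overline{B_{1/16}(0)}$ and $\widehat H_i\subset\overline{B_{1/8}(0)}$, and $\widehat H_i$ contains a point at Euclidean distance more than $1/32$ from $z_i$. Therefore $\underline L/C\le s\le C\overline L$, and $\widehat H_i$ meets one of the crossings. The crossings can be covered by $C(1+L/s)$ internal balls of radius $s$. So the sets $A_i$, for all such $i$, lie in the union of that many internal balls of radius $Cs$. Put $Y=\max\{Y(s/C),Y(Cs)\}$. Comparing volumes shows that there are at most $CY^2(1+L/s)$ such indices, and each has $w_i\le CY^2$. We may therefore take
\[
Z_{\ep,k}(z)=CY^4(1+L/s)\,\one\{\underline L/C\le s\le C\overline L\}.
\]

On the event in the indicator, $L/s\le CL/\underline L$. For fixed $s$, that event has probability $O(s^p)$ for every $p$ as $s\to0$, and polynomially small probability as $s\to\infty$. By H\"older's inequality and Proposition~\ref{prop:volume}, there is $\delta>0$ such that for every $p$,
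\[
\E[Z_{\ep,k}(z)^p\mid s_k]\le C_p\min(s_k,1/s_k)^\delta .
\]

It remains to sum over $k$. The sequence $\log s_k$ is a Gaussian random walk with nonzero drift, so its Green's function is bounded. By Kac's moment formula, for each $\delta'>0$ the sum $\sum_k\min(s_k,1/s_k)^{\delta'}$ has all moments bounded uniformly in $\ep$ and $z$. Put $b_k=\min(s_k,1/s_k)^{\delta/(2p)}$. Then
\[
\Big(\sum_kZ_{\ep,k}\Big)^p\le\Big(\sum_kb_k\Big)^{p-1}\sum_kZ_{\ep,k}^p\,b_k^{1-p},
\]
and both factors on the right have bounded expectation. By Cauchy--Schwarz, the $(p/2)$th moment of $\sum_kZ_{\ep,k}$ is bounded. Since $p$ is arbitrary, we are done.
\end{proof}

Put $\rho_\ep=\ep^{\alpha/2}$. By (F1), once $\ep$ is small we have $r_i\le\rho_\ep$ for all $i\in I$. If $|\varphi|\le M$, then $W_\ep$ is at most $\overline W_\ep=\sum_{2^{-k}\le32\rho_\ep}Z_{\ep,k}$ almost everywhere.

\begin{cor}\label{cor:weights}
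For each $M$ and $p$ there is $C$ such that for every square $S\subset B_{1/4}(0)$, we have $(\int_S\overline W_\ep^{\,p}-C|S|)_+\to0$ in probability. Consequently, along a good sequence, almost surely,
\begin{equation}\label{eq:W}
\limsup_n\int_EW_n^p\le C|E|\qquad\text{for every compact }E\subset\C .
\end{equation}
\end{cor}

\begin{proof}
The mean of $\int_S\overline W_\ep^{\,p}$ is at most $C|S|$ by Proposition~\ref{prop:weights}. Its variance tends to $0$ by Lemma~\ref{lem:decor} and dominated convergence. For \eqref{eq:W}, note that $W_n$ is supported in $B_{1/100}(0)$, and cover $E$ efficiently by finitely many rational squares.
\end{proof}

\subsection{Poincar\'e and Sobolev inequalities}

Fix a good sequence and a realization of the field. Constants may now depend on the realization and on the compact sets involved, but not on $n$ or $f$. For large $n$, every $H_i$ that meets a given compact subset of $\ud_0$ has $i\in I$.

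For $f\in L^2_{\mathrm{loc}}(\mu)$, let $f_{(i)}$ be the $\mu$-average of $f$ over $A_i$. Put $\tilde f(x)=f_{(i)}$, where $i$ is the first index with $x\in H_i$, and let $o_i=\max_{j\sim i}|f_{(i)}-f_{(j)}|$. By Jensen's inequality on $A_i\times A_j$,
\begin{equation}\label{eq:oi}
o_i^2\le2w_i\,\Gamma_n(f)(A_i).
\end{equation}
Since the $H_i$ form an open cover, for each compact connected set $\mathcal C$ we have
\begin{equation}\label{eq:chain}
\operatorname{osc}_{\mathcal C}\tilde f\le\sum_{i:H_i\cap\,\mathcal C\ne\varnothing}o_i .
\end{equation}
For an open set $O\subset\ud_0$, define $G=\sum o_ir_i^{-1}\one_{B_i}$ and $G_0=\sum o_i^2w_i^{-1}r_i^{-2}\one_{B_i}$, where both sums are over $i\in I$ with $H_i\subset O$. Cauchy--Schwarz and \eqref{eq:oi} give
\begin{equation}\label{eq:G}
G^2\le W_nG_0,\qquad\int G_0\le2\pi\,\Gamma_n(f)(O).
\end{equation}

\begin{lem}\label{lem:basic}
Let $E\subset\ud_0$ be compact.
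\begin{enumerate}[(i)]
\item We have $\limsup_n\pi_n(E)\le C|E|$, with $C$ independent of $E$.
\item There is $\alpha'>0$ such that $(\mu+\pi_n)(E\cap B_t(x))\le Ct^{\alpha'}$ for all $x$, $t$ and large $n$.
\item For large $n$, the following inequalities hold between measures on $E$:
\[
|f-\tilde f|^2\mu\le\ep^{d-\zeta}\,\Gamma_n(f),\qquad|f-\tilde f|^2(\mu+m_n+\pi_n)\le\ep^{\alpha/2}\,\Gamma_n(f).
\]
\end{enumerate}
\end{lem}

\begin{proof}
An edge starting in $H_i$ ends in $\widehat H_i$. Hence
\begin{equation}\label{eq:pi}
\pi_n(H_i)\le2r_i^2w_i\le w_i|B_i|.
\end{equation}
Summing over $i$, we see that $\pi_n(E)$ is at most the integral of $W_n$ over the $2\rho_n$-neighborhood of $E$. So (i) follows from \eqref{eq:W}.

The same bound and Cauchy--Schwarz give $\pi_n(E\cap B_t(x))\le C(t+\rho_n)$. This is enough for (ii) when $t\ge\ep^{2d/\alpha}$. By (F2), on $E$ we have $\pi_n\le2\ep^{\alpha-d-\zeta}\mu$ and $m_n\le\ep^{-\zeta}\mu$. So for $t<\ep^{2d/\alpha}$, (F1) gives $\pi_n(E\cap B_t(x))\le C\ep^{-d}t^\alpha\le Ct^{\alpha/2}$. This proves (ii).

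If $x\in H_i$, then $A_i\subset\cB_\ep(x)$, so $|f(x)-f_{(i)}|^2\le\mu(A_i)^{-1}\int_{\cB_\ep(x)}f_{xy}^2\,\mu(dy)$. Together with (F2) and the bounds on $\pi_n$ and $m_n$ above, this gives (iii).
\end{proof}

\begin{prop}\label{prop:poincare}
Let $E\subset O\subset\ud_0$, with $E$ compact and $O$ open. Let $q\ge2$, and let $\nu$ be a measure on $E$ with $\nu(B_t(x))\le C_0t^{\alpha'}$ for all $x,t$. Write $\bar f_r(x)$ for the Lebesgue average of $\tilde f$ over $B_r(x)$. There are $C,\beta>0$, depending on $\nu$ only through $C_0$ and $\alpha'$, such that for each small $r$ and all large $n$,
\begin{equation}\label{eq:poincare}
\|\tilde f-\bar f_r\|_{L^q(\nu)}\le Cr^\beta\,\Gamma_n(f)(O)^{1/2}.
\end{equation}
If $f$ vanishes outside $E$, then also
\begin{equation}\label{eq:sobolev}
\|\tilde f\|_{L^q(\nu)}\le C\,\cE_n(f)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:G}, \eqref{eq:W} and H\"older's inequality, $\|G\|_p\le C_p\Gamma_n(f)(O)^{1/2}$ for every $p\in[1,2)$. Apply \eqref{eq:chain} to the segment from $x\in E$ to a uniform point of $B_r(x)$. This segment meets $B_i$ with probability at most $C\min(1,r_i/|x-z_i|)$, which is at most $C\int_{B_i}r_i^{-1}|x-z|^{-1}dz$. Hence, once $2\rho_n\le r$,
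\[
|\tilde f(x)-\bar f_r(x)|\le C\int_{B_{2r}(x)}\frac{G(z)}{|x-z|}\,dz\le C\sum_{t=2r,\,r,\,r/2,\dots}t^{1-2/p}\Big(\int_{B_t(x)}G^p\Big)^{1/p}.
\]
By Fubini's theorem,
\[
\int\Big(\int_{B_t(x)}G^p\Big)^{q/p}\nu(dx)\le\|G\|_p^{q-p}\int G(z)^p\,\nu(B_t(z))\,dz\le C_0t^{\alpha'}\|G\|_p^q .
\]
Choose $p$ so close to $2$ that $\beta=1-2/p+\alpha'/q$ is positive. Summing over $t$ proves \eqref{eq:poincare}.

For \eqref{eq:sobolev}, take $O=\ud_0$ and use a segment of length $1$ from $x$ in a uniform direction. The function $\tilde f$ vanishes at the far end, and the same computation applies.
\end{proof}

\section{Identifying the limiting energy}\label{sec:identify}

Until Section~\ref{sec:general} we take $\varphi=0$.

\subsection{A law of large numbers}

All squares are open with sides parallel to the axes. For a square $S\subset S_0$, put $S^\ep=\{x\in S:D(x,\partial S)>4\ep\}$. Fix a slope $\theta\in\R^2$ and let $\ell(x)=\theta\cdot x$. Define
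\[
\Phi^1_\ep(S)=\Gamma_\ep(\ell)(S^\ep),\qquad\Phi^2_\ep(S)=\sup_\chi\big[\Gamma_\ep(\ell)(S)-\Gamma_\ep(\ell+\chi)(S)\big],
\]
where $\chi$ ranges over bounded Borel functions vanishing outside $S^\ep$. Thus $\Phi^2$ is the energy saved by adapting $\ell$ to the geometry at scale $\ep$.

\begin{prop}\label{prop:lln}
For $j=1,2$ there is a deterministic $\phi_j(\theta)$ such that for every square $S\subset S_0$, we have $\Phi^j_\ep(S)\to\phi_j(\theta)|S|$ in $L^1$.
\end{prop}

\begin{proof}
Let $\Phi$ denote either functional. It is nonnegative and has three further properties.
\begin{enumerate}[(a)]
\item \emph{Locality and scaling.} Only edges with an endpoint in $S^\ep$ contribute, so $\Phi_\ep(S)$ is determined by $h|_S$. If $S=z+rS_0\subset S_0$, then $B_r(z)\subset\ud$. By \eqref{eq:scaling}, $\Phi_\ep(S)$ is $r^2$ times the variable $\Phi_{\ep/\fq}(S_0)$ of $h^{z,r}$, and $\fq$ is independent of $h^{z,r}|_\ud$.

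\item \emph{Superadditivity.} If $S_1,\dots,S_k$ are disjoint subsquares of $S$, then $S_i^\ep\subset S^\ep$, and no edge joins two different sets $S_i^\ep$. Hence $\Phi_\ep(S)\ge\sum_i\Phi_\ep(S_i)$.

\item \emph{Tightness.} $\Phi_\ep(S_0)$ is at most the energy of $\ell$ on edges with an endpoint in $S_0^\ep$. Both endpoints of such an edge lie in sets $H_i$ with $i\in I$. By \eqref{eq:pi}, $\Phi_\ep(S_0)\le|\theta|^2\int W_\ep$. So Proposition~\ref{prop:weights} gives $\sup_{\ep>0}\E[\Phi_\ep(S_0)^2]<\infty$.
\end{enumerate}

\emph{Step 1: the means converge.} The function $g(t)=\E[\Phi_{e^{-t}}(S_0)]$ is bounded on $\R$. Replacing $t$ by $t+\xi b$ has the same effect as adding $b$ to the field on $S_0$. This can be done by adding $b$ times a fixed bump function supported in $\ud$. So the Cameron--Martin formula and (c) show that $g$ is Lipschitz.

Cut $S_0$ into four equal squares. By (a) and (b), $g\ge\mathcal Tg$, where $\mathcal Tg(t)=\E[g(t-N)]$ and $N$ is Gaussian with mean $\xi Q\log2$ and variance $\xi^2\log2$. The function $\psi=g-\mathcal Tg$ is nonnegative and Lipschitz. The decreasing limit $g_0=\lim_k\mathcal T^kg$ is constant, because $g$ is bounded and Gaussian laws of large variance are almost translation invariant in total variation. Therefore
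\[
g(t)=g_0+\psi(t)+\int_\R\psi(s)\,\mathsf u(t-s)\,ds,
\]
where $\mathsf u$ is the renewal density of $N$. This density is bounded and tends to $1/\E[N]$ at $+\infty$. Fatou's lemma shows that $\psi$ is integrable. Since $\psi$ is Lipschitz, it tends to $0$. By dominated convergence, $g(t)$ has a limit $g(\infty)$ as $t\to\infty$.

\emph{Step 2: asymptotic additivity.} By (a), $\E[\Phi_\ep(z+rS_0)]\to r^2g(\infty)$. Let $\Psi_{\ep,k}$ be the sum of $\Phi_\ep(S)$ over the $k\times k$ grid of subsquares of $S_0$. The difference $\Phi_\ep(S_0)-\Psi_{\ep,k}$ is nonnegative, and its mean tends to $0$. So for fixed $k$ it tends to $0$ in $L^1$.

\emph{Step 3: the limit is deterministic.} By (a) and (c), each of the $k^2$ terms of $\Psi_{\ep,k}$ has $L^2$ norm at most $Ck^{-2}$. Apply Lemma~\ref{lem:decor} to pairs of squares whose centers are at distance at least $b$, and Cauchy--Schwarz to the other pairs. For large $k$ this gives
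\[
\sup_\ep\mathrm{Var}(\Psi_{\ep,k})\le Cb^2+C_b(\log k)^{-1/2}.
\]
Let $\ep\to0$, then $k\to\infty$, and then $b\to0$. We obtain $\Phi_\ep(S_0)\to g(\infty)$ in $L^1$. The result for other squares follows from (a).
\end{proof}

\subsection{Approximate harmonic coordinates}

From now on we work along a good sequence.

\begin{prop}\label{prop:coords}
There is a deterministic $\sigma\ge0$ such that almost surely there are maps $v_n=(v_n^1,v_n^2):\C\to\R^2$ with the following properties.
\begin{enumerate}[(i)]
\item $v_n$ tends uniformly to the identity map $x\mapsto(x^1,x^2)$.
\item $\Gamma_n(v_n^i,v_n^j)\to\sigma\delta_{ij}\,dx$ weakly on $S_0$.
\item $\cE_n(u_n,v_n^i)\to0$ whenever the $u_n$ are bounded functions, supported in a fixed compact subset of $S_0$, with $\sup_n\cE_n(u_n)<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
For a square $S\subset S_0$, let $u_{n,S}(x)$ be the expectation of $\ell$ at the point where the walk from $x$ first lies outside $S^\ep$. This function is linear in $\theta$, equals $\ell$ outside $S^\ep$, and satisfies $|u_{n,S}-\ell|\le|\theta|\operatorname{diam}S$. By \eqref{eq:form}, it is $\cE_n$-orthogonal to all bounded functions vanishing outside $S^\ep$. So $\chi=u_{n,S}-\ell$ attains the supremum that defines $\Phi^2$, and
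\[
\Gamma_n(u_{n,S})(S)=\Phi^1_n(S)-\Phi^2_n(S)+\Gamma_n(\ell)(S\setminus S^\ep).
\]
The last term tends to $0$ by Lemma~\ref{lem:basic}(i). The left side is a nonnegative quadratic form in $\theta$, so $\phi_1-\phi_2$ is one too. It is invariant under rotation by $\pi/2$, so it equals $\sigma|\theta|^2$ for some $\sigma\ge0$. Thus for rational $S$,
\begin{equation}\label{eq:cell}
\Gamma_n(u_{n,S})(S)\to\sigma|\theta|^2|S| .
\end{equation}

Let $u_{n,k}$ equal $u_{n,S}$ on each square $S$ of the $k\times k$ grid, and $\ell$ elsewhere. Then $\Gamma_n(u_{n,k})(S)=\Gamma_n(u_{n,S})(S)$ for each such $S$. Also $u_{n,k}-u_{n,1}$ vanishes outside $S_0^\ep$. By orthogonality and \eqref{eq:cell},
\[
\cE_n(u_{n,k}-u_{n,1})=\sum_S\Gamma_n(u_{n,S})(S)-\Gamma_n(u_{n,S_0})(S_0)\to0 .
\]
Choose $k_n\to\infty$ so slowly that this still holds with $k=k_n$, for both coordinate slopes. Define $v_n$ by $\theta\cdot v_n=u_{n,k_n}$.

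Property (i) is immediate. Property (iii) holds because $\cE_n(u_n,u_{n,1})=0$ for large $n$. For fixed $k$ we have $\cE_n(\theta\cdot v_n-u_{n,k})\to0$, so $\Gamma_n(\theta\cdot v_n)(S)\to\sigma|\theta|^2|S|$ for each square of the $k\times k$ grid. Since $k$ is arbitrary, polarization gives (ii).
\end{proof}

We now deduce the two halves of $\Gamma$-convergence.

\begin{lem}\label{lem:upper}
For $g\in C_c^\infty(S_0)$, the functions $g_n=g\circ v_n$ converge uniformly to $g$. Their supports eventually lie in any given neighborhood of the support of $g$, and $\Gamma_n(g_n)\to\sigma|\nabla g|^2dx$ weakly. Moreover, $\sigma>0$.
\end{lem}

\begin{proof}
Uniformly over edges that start in $S_0$, we have $(g_n)_{xy}=\nabla g(x)\cdot(v_n)_{xy}+o(1)|(v_n)_{xy}|$. So the first claims follow from Proposition~\ref{prop:coords}(i) and (ii). If $\sigma=0$, then $\cE_n(g_n)\to0$. Then \eqref{eq:sobolev} and Lemma~\ref{lem:basic}(iii) give $g_n\to0$ in $L^2(\mu)$, which is false for $g\ne0$.
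\end{proof}

\begin{lem}\label{lem:lower}
Let $O\subset S_0$ be open. Suppose that the $f_n$ are uniformly bounded, converge in $L^2(O,\mu)$, and satisfy $\liminf_n\Gamma_n(f_n)(O)<\infty$. Then the limit agrees $\mu$-a.e.\ with some $f\in H^1(O)$, and
\[
\liminf_n\Gamma_n(f_n)(O)\ge\sigma\int_O|\nabla f|^2 .
\]
\end{lem}

\begin{proof}
Pass to a subsequence that attains the lower limit and along which $\tilde f_n$ has a weak-$*$ limit $f$ in $L^\infty(O,dx)$. Let $f^{(r)}(x)$ be the average of $f$ over $B_r(x)$. The corresponding averages of $\tilde f_n$ converge to $f^{(r)}$ locally uniformly. By Lemma~\ref{lem:basic} and \eqref{eq:poincare}, for compact $E\subset O$ and small $r$,
\begin{equation}\label{eq:close}
\limsup_n\|f_n-f^{(r)}\|_{L^2(E,\,\mu+\pi_n)}\le Cr^\beta .
\end{equation}

The symmetry of $J_n$ gives the Leibniz rule
\begin{equation}\label{eq:leibniz}
\int\psi\,d\Gamma_n(u,v)+\int u\,d\Gamma_n(\psi,v)=\cE_n(\psi u,v)
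\end{equation}
for $\psi\in C_c^\infty(O)$ and locally bounded $u,v$. Suppose that $u=u_n$ is uniformly bounded and has bounded energy in $O$. Then $\psi u_n$ has bounded energy, by Lemma~\ref{lem:basic}(i). So for $v=v_n^i$, the right side of \eqref{eq:leibniz} tends to $0$.

First take $u=v_n^j-x^j$, which tends to $0$ uniformly. Then the second term of \eqref{eq:leibniz} also tends to $0$, so $\Gamma_n(x^j,v_n^i)\to\sigma\delta_{ij}\,dx$ vaguely on $O$. By Taylor expansion, $\Gamma_n(\psi,v_n^i)\to\sigma\,\partial_i\psi\,dx$ weakly.

Next take $u=f_n$. By Cauchy--Schwarz and \eqref{eq:close}, replacing $f_n$ by the continuous function $f^{(r)}$ in the second term of \eqref{eq:leibniz} costs at most $Cr^\beta+o(1)$. Letting $n\to\infty$ and then $r\to0$, we find that
\[
\int\psi\,d\Gamma_n(f_n,v_n^i)\to-\sigma\int f\,\partial_i\psi .
\]

Now let $\boldsymbol\psi\in C_c^\infty(O;\R^2)$. Integrate the inequality
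\[
(f_n)_{xy}^2\ge2(f_n)_{xy}\,\boldsymbol\psi(x)\cdot(v_n)_{xy}-\big(\boldsymbol\psi(x)\cdot(v_n)_{xy}\big)^2
\]
against $\frac12J_n$ over $x\in O$. In the limit we get
\[
\lim_n\Gamma_n(f_n)(O)\ge-2\sigma\int f\operatorname{div}\boldsymbol\psi-\sigma\int|\boldsymbol\psi|^2 .
\]
Taking the supremum over $\boldsymbol\psi$ shows that $f\in H^1(O)$ and proves the inequality. Finally, $f^{(r)}\to f$ quasi-everywhere, and hence $\mu$-a.e. So \eqref{eq:close} identifies $f$ with the limit of $f_n$ in $L^2(O,\mu)$.
\end{proof}

\subsection{General fields}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We may work in the standard setting along a good sequence. The estimates of Section~\ref{sec:tight} hold for $h+\varphi$. Lemmas~\ref{lem:upper} and~\ref{lem:lower} hold for $h$, along $t\ep_n$ for every rational $t>0$.

\emph{Compactness.} Let $f_n$ be as in (i). By Lemma~\ref{lem:basic}(iii), $f_n-\tilde f_n\to0$ in $L^2(\mu)$. By \eqref{eq:sobolev} with $\nu$ equal to Lebesgue measure, $\tilde f_n$ is bounded in $L^2(dx)$. So for fixed $r$, the averages of $\tilde f_n$ over disks of radius $r$ are bounded and equicontinuous. By \eqref{eq:poincare}, they are within $Cr^\beta$ of $\tilde f_n$ in $L^2(\mu)$ for large $n$. Hence $(f_n)$ is relatively compact.

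\emph{Lower bound.} Suppose that $f_n\to f$. Truncation decreases energy, so we may assume that the $f_n$ are uniformly bounded, and remove the truncation at the end. Lemma~\ref{lem:sandwich} on $\overline{S_0}$ and Lemma~\ref{lem:lower} show that $f\in H^1(S_0)$. By (F4), $f$ vanishes outside $\overline U$, so $f\in H^1_0(U)$. Cut $S_0$ into squares near each of which $\varphi$ varies by at most $\delta$. Apply the same two lemmas on each square and add the results. This gives $\liminf_n\cE_n(f_n)\ge e^{-6\gamma\delta}\sigma\int|\nabla f|^2$. Let $\delta\to0$.

\emph{Upper bound.} Let $g\in C_c^\infty(U)$. Take a finite smooth partition of unity $(\chi_j)$ near $\overline U$, such that $\varphi$ varies by at most $\delta$ near the support of each $\chi_j$. Let $t_j$ be the corresponding number $t_+$ from Lemma~\ref{lem:sandwich}. Let $g_n^j$ be the functions given by Lemma~\ref{lem:upper} for $h$ along $t_j\ep_n$, and put $g_n=\sum_j\chi_jg_n^j$. Then $g_n\to g$ uniformly, $g_n$ eventually vanishes outside $U$, and
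\[
(g_n)_{xy}=\sum_j\chi_j(x)(g_n^j)_{xy}+\sum_j\big(g_n^j(y)-g(y)\big)(\chi_j)_{xy}.
\]
The second sum is $o(1)|x-y|$, so its energy tends to $0$ by Lemma~\ref{lem:basic}(i). By convexity, the first sum contributes at most $e^{6\gamma\delta}\sigma\sum_j\int\chi_j|\nabla g|^2+o(1)$. Now (ii) follows from the lower bound, a diagonal argument in $\delta$, and the density of $C_c^\infty(U)$ in $H^1_0(U)$.
\end{proof}

\section{Convergence of the walk}\label{sec:walk}

We remain in the standard setting, along a good sequence, and put $c=2\sigma/a_1$. Theorem~\ref{thm:energy} will give convergence of resolvents in $L^2(\mu)$. To treat every starting point, we upgrade this to uniform convergence.

\begin{lem}\label{lem:norms}
If $f_n$ vanish outside $U$, have bounded energy and converge to $f$ in $L^2(\mu)$, then $\int f_n^2\,dm_n\to a_1\int f^2d\mu$. Also $\int f_ng\,dm_n\to a_1\int fg\,d\mu$ for bounded $g$.
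\end{lem}

\begin{proof}
By Proposition~\ref{prop:speed}, $V_n$ is bounded in $L^2(\ud_0,\mu)$ and converges weakly to $a_1$ there. By Lemma~\ref{lem:basic}(iii), we may replace $f_n$ by $\tilde f_n$. By \eqref{eq:sobolev}, $\tilde f_n$ is bounded in $L^8(\mu)$, so it converges to $f$ in $L^4(\mu)$. Both claims follow.
\end{proof}

\subsection{Exit times and equicontinuity}

Let $\tau_B$ be $\ep^d$ times the first step at which the walk lies outside $B$. The next proof is Stampacchia's level set iteration.

\begin{lem}\label{lem:exit}
For disks $B$ inside a fixed compact subset of $\ud_0$, we have $\limsup_n\sup_x\mathbf E_x[\tau_B]\le C\mu(\overline B)^{1/2}$.
\end{lem}

\begin{proof}
Let $f$ vanish outside a set $A\subset B$. Norms in this proof are in $L^2(m_n)$ unless indicated. By \eqref{eq:sobolev} with $q=8$ and the $L^2(\mu)$ bound on $V_n$, we have $\|\tilde f\|^2_{L^4(m_n)}\le C\cE_n(f)$. With Lemma~\ref{lem:basic}(iii), this gives
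\begin{equation}\label{eq:FK}
\|f\|^2\le C\big(\ep^{\alpha/2}+m_n(A)^{1/2}\big)\cE_n(f).
\end{equation}

The function $v(x)=\mathbf E_x[\tau_B]$ is bounded for fixed $n$, by compactness of $\overline B$. It satisfies $v-P_nv=\ep^d$ on $B$. For $t\ge0$, put $N(t)=m_n\{v>t\}$ and $\Lambda(t)=C(\ep^{\alpha/2}+N(t)^{1/2})$. By \eqref{eq:form},
\[
\cE_n((v-t)_+)\le\cE_n(v,(v-t)_+)=\int(v-t)_+\,dm_n\le N(t)^{1/2}\|(v-t)_+\| .
\]
Together with \eqref{eq:FK}, this gives $\|(v-t)_+\|\le\Lambda(t)N(t)^{1/2}$. By Chebyshev's inequality, $N(t+2\Lambda(t))\le N(t)/4$.

Start from $t=0$ and iterate $\lceil3d\log_2(1/\ep)\rceil$ times. We reach a level $t_*\le Cm_n(B)^{1/2}+o(1)$ with $\|(v-t_*)_+\|\le C\ep^{3d}$. By (F2) and Cauchy--Schwarz, $P_n(v-t_*)_+\le\ep^{-d/2-\zeta}\|(v-t_*)_+\|$ on $B$. So $v\le\ep^d+t_*+o(1)$ everywhere. Proposition~\ref{prop:speed} finishes the proof.
\end{proof}

We next combine this with the Courant--Lebesgue argument, which finds a circle of small oscillation.

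\begin{lem}\label{lem:equi}
Suppose that the $u_n$ vanish outside $U$, have bounded energy, and satisfy $|u_n|+\ep^{-d}|P_nu_n-u_n|\le C$ on $U$. Then for every $x_0\in\overline U$,
\[
\lim_{r\to0}\limsup_n\operatorname{osc}_{B_r(x_0)}u_n=0 .
\]
\end{lem}

\begin{proof}
Fix a small $r$, and define $o_i$, $G$ and $G_0$ using $f=u_n$ and $O=\ud_0$. For $t\in[r,\sqrt r]$, let $\omega(t)$ be the sum of $o_i$ over the $H_i$ that meet the circle $\partial B_t(x_0)$. By \eqref{eq:chain}, it bounds the oscillation of $\tilde u_n$ on that circle. Let $\mathbb A=\{r/2\le|z-x_0|\le2\sqrt r\}$. By \eqref{eq:G} and \eqref{eq:W}, for large $n$,
\[
\int_r^{\sqrt r}\omega(t)\frac{dt}t\le C\int_{\mathbb A}\frac{G(z)}{|z-x_0|}\,dz\le C\Big(\int_{\mathbb A}\frac{W_n(z)}{|z-x_0|^2}\,dz\Big)^{1/2}\le C(\log(1/r))^{1/2}.
\]
So $\omega(t)\le C(\log(1/r))^{-1/2}$ for at least half of the radii, with respect to $dt/t$.

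We also need to control $u_n$ itself near the circle. If $x\in\mathbb A$ and $D(x,y)<\ep$, then
\begin{equation}\label{eq:pointwise}
|P_nu_n(y)-\tilde u_n(x)|\le C\ep^{-2\zeta}\,\Gamma_n(u_n)(\cB_{3\ep}(x))^{1/2}.
\end{equation}
Indeed, Lemma~\ref{lem:basic}(iii) and (F2) give this bound for $|P_n(u_n-\tilde u_n)(y)|$. By (F2), at most $C\ep^{-2\zeta}$ sets $H_i$ meet $\cB_{2\ep}(x)$, and each has $w_i\le C\ep^{-2\zeta}$. So \eqref{eq:oi} and \eqref{eq:chain} give the same bound for the oscillation of $\tilde u_n$ on $\cB_{2\ep}(x)$, which contains $\cB_\ep(y)$.

Call $x\in\mathbb A$ \emph{rough} if $\Gamma_n(u_n)(\cB_{3\ep}(x))>\ep^{10\zeta}$. A $6\ep$-separated set of rough points has at most $C\ep^{-10\zeta}=C\ep^{-\alpha/2}$ elements. By (F1), the rough points are covered by that many disks of radius $C\ep^\alpha$. So the radii whose circles contain a rough point have measure tending to $0$. For large $n$ we can therefore choose $t\in[r,\sqrt r]$ such that $\partial B_t(x_0)$ has no rough point and $\omega(t)\le C(\log(1/r))^{-1/2}$.

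Start the walk in $B_r(x_0)\cap U$ and stop it on leaving $B_t(x_0)\cap U$. If the exit point $y$ lies in $U$, then it is within $D$-distance $\ep$ of some $x\in\partial B_t(x_0)$. By \eqref{eq:pointwise}, $u_n(y)=\tilde u_n(x)+o(1)$, uniformly. If $x_0\in U$, then for small $r$ and large $n$ this is the only case. If $x_0\in\partial U$, the exit point may also lie outside $U$, where $u_n=0$. But then the circle contains a point at distance at least $r/2$ from $U$, and $\tilde u_n=0$ there.

In either case, the values of $u_n$ at the exit points lie in an interval of length $\omega(t)+o(1)$. This interval contains $0$ if $x_0\in\partial U$. Optional stopping and Lemma~\ref{lem:exit} now give
\[
\limsup_n\operatorname{osc}_{B_r(x_0)}u_n\le C(\log(1/r))^{-1/2}+C\mu\big(\overline{B_{\sqrt r}(x_0)}\big)^{1/2},
\]
which tends to $0$ with $r$.
\end{proof}

\subsection{Proofs of the main results}

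\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $\mathcal L$ be the generator on $C_0(U)$ of LBM killed on leaving $U$, and put $\mathcal L_n=\ep^{-d}(P_n-1)$. Fix $g\in C_0(U)$. Let $u_n$ be the unique bounded function that vanishes outside $U$ and solves $u_n-\mathcal L_nu_n=g$ on $U$. We have $\|u_n\|_\infty\le\|g\|_\infty$. By \eqref{eq:form}, $u_n$ minimizes
\[
\cE_n(u)+\int(u^2-2gu)\,dm_n
\]
among functions vanishing outside $U$. In particular, its energy is bounded.

By Theorem~\ref{thm:energy} and Lemma~\ref{lem:norms}, $u_n$ converges in $L^2(\mu)$ to the unique minimizer over $H^1_0(U)$ of
\[
\sigma\int|\nabla u|^2+a_1\int(u^2-2gu)\,d\mu .
\]
By (F4), this minimizer is $u=(1-c\mathcal L)^{-1}g\in C_0(U)$. Since $\mu$ has full support, Lemma~\ref{lem:equi} shows that $u_n\to u$ uniformly. Then $\mathcal L_nu_n=u_n-g$ converges to $c\mathcal Lu$ uniformly on $U$.

As $g$ varies, $u$ ranges over the whole domain of $\mathcal L$. This is the hypothesis of the Trotter--Kurtz approximation theorem for Markov chains \cite[Theorems 1.6.5 and 4.2.12]{EK}, applied on the one-point compactification of $U$. It follows that whenever $x_n\to x\in U$, the rescaled walk from $x_n$, killed on leaving $U$, converges in law to $\mathsf B_{c\,\cdot}$ started from $x$ and killed in the same way.

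Now return to a general admissible field. By Section~\ref{sec:strategy}, every sequence of $\ep$ tending to $0$ has a subsequence along which the above holds almost surely for a family of domains $U$ exhausting $\Omega$. Planar Brownian motion is recurrent and does not hit points. So on each bounded time interval, LBM stays in a compact subset of $\Omega$. Taking $U$ large removes the killing, and we get $\mathbf P^{\ep_n}_{x_n}\to\mathbf P_x$ whenever $x_n\to x\in\Omega$. In the same way, the Feller property gives $\mathbf P_{x_n}\to\mathbf P_x$. Hence $\sup_{x\in K}\mathrm d_{\mathrm P}(\mathbf P^{\ep_n}_x,\mathbf P_x)\to0$ almost surely along the subsequence. This proves convergence in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
By \eqref{eq:form}, the quantity in question is the $k$th min-max value of $\cE_\ep(f)/\int f^2dm_\ep$ over functions vanishing outside $U$. We work along a good sequence.

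Apply Theorem~\ref{thm:energy}(ii) to the first $k$ eigenfunctions of LBM. By part (i) and the parallelogram law, the energies of all linear combinations converge. Their norms converge by Lemma~\ref{lem:norms}. This gives the upper bound.

For the lower bound, take $m_n$-orthonormal bases of nearly optimal $k$-dimensional spaces. Their energies are bounded, by the upper bound. By Theorem~\ref{thm:energy}(i) and Lemma~\ref{lem:norms}, along a subsequence they converge to an $a_1\mu$-orthonormal family in $H^1_0(U)$. Apply the lower bound of Theorem~\ref{thm:energy}(i) to each linear combination.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK81} M. A. Akcoglu and U. Krengel. Ergodic theorems for superadditive processes. \emph{J. Reine Angew. Math.} 323, 1981.

\bibitem{AK16} S. Andres and N. Kajino. Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions. \emph{Probab. Theory Related Fields} 166, 2016.

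\bibitem{AFS} M. Ang, H. Falconet and X. Sun. Volume of metric balls in Liouville quantum gravity. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{Ber} N. Berestycki. Diffusion in planar Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51, 2015.

\bibitem{BG} N. Berestycki and E. Gwynne. Random walks on mated-CRT planar maps and Liouville Brownian motion. \emph{Comm. Math. Phys.} 395, 2022.

\bibitem{BW} N. Berestycki and M. D. Wong. Weyl's law in Liouville quantum gravity. arXiv:2307.05407.

\bibitem{CY} Z.-Q. Chen and Y. Yu. Discrete approximation to time-changed Brownian motions. arXiv:2609.07789.

\bibitem{DM} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368, 1986.

\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.

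\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

\bibitem{DS} B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{GRV2} C. Garban, R. Rhodes and V. Vargas. On the heat kernel and the Dirichlet form of Liouville Brownian motion. \emph{Electron. J. Probab.} 19, 2014.

\bibitem{GRV} C. Garban, R. Rhodes and V. Vargas. Liouville Brownian motion. \emph{Ann. Probab.} 44, 2016.

\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

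\bibitem{GMS20} E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem{GMS22} E. Gwynne, J. Miller and S. Sheffield. An invariance principle for ergodic scale-free random environments. \emph{Acta Math.} 228, 2022.

\bibitem{GS} E. Gwynne and J. Sung. The Minkowski content measure for the Liouville quantum gravity metric. arXiv:2211.04701.

\bibitem{Holden} N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501.

\bibitem{Janson} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{KS} N. Korevaar and R. Schoen. Sobolev spaces and harmonic maps for metric space targets. \emph{Comm. Anal. Geom.} 1, 1993.

\bibitem{KuSt} T. Kumagai and K.-T. Sturm. Construction of diffusion processes on fractals, $d$-sets, and general metric measure spaces. \emph{J. Math. Kyoto Univ.} 45, 2005.

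\bibitem{LM} G. Lebeau and L. Michel. Semi-classical analysis of a random walk on a manifold. \emph{Ann. Probab.} 38, 2010.

\bibitem{MS} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding. \emph{Ann. Probab.} 49, 2021.

\bibitem{MT} F. Murat and L. Tartar. $H$-convergence. In \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.

\bibitem{OAI} OpenAI. Random walks on critical FK--Ising maps and Liouville Brownian motion. Preprint, github.com/openai/math, 2026.

\bibitem{Sturm} K.-T. Sturm. Diffusion processes and heat kernels on metric spaces. \emph{Ann. Probab.} 26, 1998.

\end{thebibliography}

\end{document}
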